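# Local isoparametric submanifolds of symmetric spaces extend to global foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Domínguez-Vázquez and Kollross completed the classification of global isoparametric foliations of complex and quaternionic projective spaces. They left open whether every isoparametric submanifold of $\mathbb HP^n$, or of another symmetric space of compact type, belongs to such a foliation. We prove that it does, in every simply connected symmetric space and, more generally, in every simply connected naturally reductive space. The submanifold need not be complete, its codimension is arbitrary, and its sections need not be flat. In particular, we obtain the local classification of isoparametric submanifolds of $\mathbb HP^n$.

## 1. Introduction

Following Heintze, Liu and Olmos [HLO], a smooth immersed submanifold $M$ of a Riemannian manifold $N$ is *isoparametric* if:

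- its normal bundle is flat;
- each normal space is tangent to a totally geodesic submanifold of the same dimension, called a *section*;
- locally, its nearby parallel submanifolds have constant mean curvature in radial directions.

These conditions are local. Throughout, $M$ is connected, of dimension $m\ge1$ and codimension $k\ge1$.

A singular Riemannian foliation of a complete manifold is *polar* if through every point there is a complete totally geodesic submanifold that meets all leaves, always orthogonally. It is *isoparametric* if, in addition, its regular leaves have parallel mean curvature. Its regular leaves are then isoparametric submanifolds. On simply connected symmetric spaces of compact type, all polar foliations are isoparametric [LR].

### Previous results

The global foliations of $\mathbb CP^n$ and $\mathbb HP^n$ were classified by Domínguez-Vázquez [Do], Domínguez-Vázquez and Gorodski [DG], and, in the last open cases, Domínguez-Vázquez and Kollross [DK]. Recently Domínguez-Vázquez, Mendes and Radeschi [DMR] classified those of the Cayley plane. Wiesendorf [Wi], completing work of Lytchak [Ly], proved that nontrivial polar foliations of compact simply connected irreducible symmetric spaces of higher rank have flat sections. All these theorems assume a foliation of the whole space.

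Local isoparametric submanifolds are known to extend to global foliations in space forms [Mü, Te, Wu], in $\mathbb CP^n$ [Do], and, for hypersurfaces, in $\mathbb HP^n$ [DG]. See also [CLY] for products of space forms. In compact simply connected symmetric or normal homogeneous spaces, the extension is known for *compact* submanifolds with *flat* sections [TT, HLO]. Töben [Tö] gave a criterion for closed submanifolds with non-flat sections.

The local extension problem is recorded as open in [DK, Remark 3.1], both for $\mathbb HP^n$ and for the other symmetric spaces of compact type. See also [DG, Remark 2.3].

### New results

**Theorem A.** *Let $N$ be a simply connected naturally reductive homogeneous Riemannian manifold, for example any simply connected symmetric space. Every isoparametric submanifold $M$ of $N$ is an open part of a regular leaf of a unique isoparametric foliation of $N$. The leaves of this foliation are closed.*

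Thus the classification concluded in [DK] holds with a global foliation replaced by an arbitrarily small piece of one submanifold.

**Corollary B.** *For $n\ge2$, the isoparametric submanifolds of $\mathbb HP^n$, of any codimension, are exactly the open parts of regular leaves of the polar foliations classified in [DG, DK]. Their sections are totally real, and their Hopf preimages are isoparametric in $S^{4n+3}$.*

The other global results become local as well.

**Corollary C.** *Let $M\subset N$ be isoparametric.*

1. *If $N=\mathbb OP^2$, then $k\le2$. If $k=1$, then $M$ is an open part of a geodesic sphere or of a tube around a totally geodesic $\mathbb HP^2$. If $k=2$, it is congruent to an open part of a regular leaf of one of the six codimension two foliations in [DMR, Table 1].*
2. *If $N$ is a compact simply connected irreducible symmetric space of rank at least two, then $M$ has flat sections.*

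The proof rests on an estimate that bounds the radius of analytic continuation of a function in terms of iterated Laplacians at a single point (§3). We apply it to the squared distance from a parallel or focal submanifold of $M$. This extends the foliation over balls of uniform size, even at singular points (§5). A monodromy argument finishes the proof (§6).

The estimate adapts to curved spaces the Euclidean identity $\Delta^l(u^2)=2^l|\nabla^lu|^2$ for harmonic $u$, which underlies Münzner's proof of algebraicity [Mü]. Steps 3 and 4 in §5 are local counterparts of the slice theorems in [PT, A1, Tö]. The final step is modelled on Nomizu's extension of local Killing fields [No].

## 2. Results used

"Analytic" means real analytic, and $\Delta=\operatorname{div}\nabla$. The manifold $N$ of Theorem A is complete and analytic, and has positive injectivity radius.

**(F1)** (Kostant [Ko]; see [DZ].) One can write $N=G/K$ so that $\mathfrak g$ has a nondegenerate invariant symmetric bilinear form $\beta$, with an orthogonal decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak m$, where $\beta|_{\mathfrak m}$ is positive definite and gives the metric. The geodesics are the curves $g\exp(tX)K$, $X\in\mathfrak m$. For symmetric spaces, take suitable multiples of the Killing forms and the Euclidean metric on the flat factor.

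**(F2)** (Terng [Te, Theorem 3.4]; [PT, Chapter 6].) Let $S_0$ be a connected immersed submanifold of a Euclidean space $V$, contained in a sphere about $0$. Suppose its normal bundle is flat and its principal curvatures along parallel normal fields are constant. Then $S_0$ is an open part of a compact connected embedded analytic submanifold $S$ with the same properties and with trivial normal holonomy. The maps $z\mapsto z+\eta(z)$, for parallel normal fields $\eta$ of $S$, are submersions onto the leaves of a polar foliation of $V$. Its sections are the linear subspaces $\nu_zS$.

**(F3)** ([KN, Theorems II.10.8 and VI.6.1].)

- (a) The restricted holonomy group of an analytic connection equals its local holonomy group.
- (b) An affine map from a connected open subset of a simply connected analytic Riemannian manifold into a complete analytic Riemannian manifold extends uniquely to a global affine map.

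**(F4)** ([A2, Theorem 1.4], [A1], [Ly, §2.1].) A singular Riemannian foliation of a complete manifold is polar if its normal distribution on the regular set is integrable. In a polar foliation, every vector normal to a leaf is tangent to a section, and regular points are dense in every section. The singular set is closed and is a locally finite union of submanifolds of codimension at least two. If the manifold is simply connected, the leaves are closed.

## 3. A uniform continuation estimate

Regard functions on $N$ as right $K$-invariant functions on $G$, and elements of $\mathfrak g$ as left invariant vector fields. For a local function $u$, define a function $u_j$ with values in the Euclidean space $E_j=(\mathfrak m^*)^{\otimes j}$ by
$$u_j(Z_1,\dots,Z_j)=Z_1\cdots Z_ju,\qquad u_0=u.$$

**Lemma 1.** *There is a constant $c\ge 0$ such that every local harmonic function $u$ on $N$ satisfies*
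$$2^l|u_l|^2\le(\Delta+cl^2)^l(u^2)\qquad\text{for all }l\ge1 .$$

*Proof.* Choose an orthonormal basis $X_i$ of $\mathfrak m$ and an orthogonal basis $Y_\alpha$ of $\mathfrak k$ with $\beta(Y_\alpha,Y_\alpha)=\epsilon_\alpha=\pm1$. By (F1), the operator $\Box=\sum X_i^2$ equals $\Delta$ on functions on $N$. The Casimir operator $\Omega=\Box+\sum\epsilon_\alpha Y_\alpha^2$ commutes with $\mathfrak g$ and annihilates $u$. Hence $\Omega u_j=0$.

Let $\rho_j$ be the natural skew-symmetric representation of $\mathfrak k$ on $E_j$. For $Y\in\mathfrak k$, commuting $Y$ past $Z_1,\dots,Z_j$ and using $Yu=0$ gives $Yu_j=-\rho_j(Y)u_j$. Therefore
$$\Box u_j=V_ju_j,\qquad V_j=-\sum_\alpha\epsilon_\alpha\rho_j(Y_\alpha)^2 .$$
The endomorphism $V_j$ is symmetric. It is $\mathfrak k$-equivariant, being a Casimir operator of $\mathfrak k$, and it commutes with every $\mathfrak k$-equivariant endomorphism. Also $\|2V_j\|\le cj^2$, where $c=2\sum\|\rho_1(Y_\alpha)\|^2$.

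Fix $l$ and put $\lambda=cl^2$. Call an endomorphism $Q$ of $E_j$ *positive* if it is symmetric, positive semidefinite and $\mathfrak k$-equivariant. For such $Q$,
$$(\Box+\lambda)\langle Qu_j,u_j\rangle=2\langle(1\otimes Q)u_{j+1},u_{j+1}\rangle+\langle Q(\lambda+2V_j)u_j,u_j\rangle .$$
The endomorphism $1\otimes Q$ is positive. If $j\le l$, so is $Q(\lambda+2V_j)$, as a product of commuting positive endomorphisms. By induction on $i\le l$,
$$(\Box+\lambda)^i(u^2)=2^i|u_i|^2+\sum_{j<i}\langle Q_{ij}u_j,u_j\rangle$$
with all $Q_{ij}$ positive. Take $i=l$. ∎

Define the *signature* of an analytic function germ $f$ at $q\in N$ to be the array of numbers
$$\Delta^i\big(\Delta^jf\cdot\Delta^lf\big)(q),\qquad i,j,l\ge0 .$$

**Proposition 2.** *For each analytic germ $f_*$ there is $r>0$ such that every analytic germ $f$, at any point $q\in N$, with the same signature as $f_*$ extends analytically to the ball $B(q,r)$.*

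*Proof.* The space $N\times\mathbb R$ also has the form (F1), and its Laplacian is $\bar\Delta=\Delta+\partial_t^2$. By the Cauchy–Kovalevskaya theorem,
$$u=\sum_{j\ge0}\frac{(-1)^jt^{2j}}{(2j)!}\,\Delta^jf$$
is a harmonic function near $(q,0)$. We have
$$\bar\Delta^s(u^2)(q,0)=\sum_{i+j+l=s}(-1)^{j+l}\binom si\binom{2j+2l}{2j}\,\Delta^i(\Delta^jf\cdot\Delta^lf)(q).$$
So these numbers equal the corresponding numbers for the function $u_*$ built from $f_*$.

Apply Cauchy's estimates to $u_*^2$ on $s$ nested complex polydiscs, with gaps proportional to $1/s$. This gives a constant $C>0$, depending only on $f_*$, with
$$|\bar\Delta^s(u^2)(q,0)|\le C^{s+1}s^{2s}\qquad(s\ge0,\ 0^0=1).$$
By Lemma 1 on $N\times\mathbb R$ and the binomial theorem, at a group element over $(q,0)$ we have
$$2^l|u_l|^2\le C(C+c)^l\,l^{2l}.$$
Since $l^l\le 3^l\,l!$, it follows that $|u_l|\le\sqrt C\,r^{-l}\,l!$ for some $r>0$ depending only on $C$ and $c$. Take $r$ smaller than the injectivity radius of $N$.

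The Taylor series of $u\circ\exp_{(q,0)}$ is $\sum_l u_l(Z,\dots,Z)/l!$. By the Cauchy–Schwarz inequality, it converges locally uniformly for complex $Z$ with $|Z|<r$. Restricting to $t=0$ gives the extension of $f$. ∎

## 4. Sweeps and germs of foliations

Let $(\Sigma,h)$ be a complete simply connected analytic Riemannian $k$-manifold, and let $\theta\not\equiv0$ be an analytic function on it. Orient $N$ and $\Sigma$.

A *sweep* of type $(\Sigma,\theta)$ is an analytic map $\Phi:D\times\Sigma\to N$, where $D$ is a connected analytic $m$-manifold, such that:

- **(S1)** each $\Phi(x,\cdot)$ is a totally geodesic isometric immersion;
- **(S2)** $d\Phi(TD)\perp d\Phi(T\Sigma)$ at every point;
- **(S3)** $\Phi^*\mathrm{vol}_N=\theta\,\mu\wedge\mathrm{vol}_\Sigma$ for a nowhere vanishing $m$-form $\mu$ on $D$.

Where $\theta\ne0$, the map $\Phi$ is a local diffeomorphism, and the metric takes the form $g_\tau\oplus h$, $\tau\in\Sigma$. On this set the divergence formula gives, for local functions $w$ on $N$ and $\psi$ on $\Sigma$,
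$$w\circ\Phi=\psi\ \Longrightarrow\ (\Delta w)\circ\Phi=\mathcal L\psi,\qquad \mathcal L\psi:=\theta^{-1}\operatorname{div}_h(\theta\nabla\psi).\tag{1}$$

We will twice use the following observation.

**(E)** *Let $e_x:T_\sigma\Sigma\to TN$ be a linear isometric embedding into a tangent space, depending analytically on $x\in D$. Suppose the map $\Phi(x,\exp_\sigma a)=\exp(e_xa)$, defined on the product of $D$ and a normal ball about $\sigma$, satisfies (S1) and (S2) on some nonempty open set. Then it extends to an analytic map on $D\times\Sigma$ satisfying (S1) and (S2).*

Indeed, (S1) and (S2) are analytic identities, so they persist on connected domains. Each $\Phi(x,\cdot)$ extends to $\Sigma$ by (F3b). Its differential $e'_x$ at a point $\tau$ is obtained from $e_x$ by parallel transport along a geodesic from $\sigma$ to $\tau$ and along its image. So $e'_x$ is analytic in $x$. The formula $\Phi(x,\exp_\tau b)=\exp(e'_xb)$ then shows that the extension is jointly analytic.

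**Lemma 3.** *Let $p_0\in M$. There are a pair $(\Sigma,\theta)$, a point $\sigma_0$ with $\theta(\sigma_0)\neq0$, a neighbourhood $D$ of $p_0$ in $M$, and a sweep $\Phi_0:D\times\Sigma\to N$ such that $\Phi_0(\cdot,\sigma_0)$ is the inclusion. For $\tau$ near $\sigma_0$, the maps $\Phi_0(\cdot,\tau)$ parametrize the parallel submanifolds of $D$.*

*Proof.* By [HLO, Propositions 2.2, 2.3 and Corollary 2.6], the parallel submanifolds and the sections identify a neighbourhood of $p_0$ with a product $D\times B$. The metric is $g_\tau\oplus h$, and $\mathrm{vol}(g_\tau)=\theta(\tau)\,\mathrm{vol}(g_{\sigma_0})$ for a positive function $\theta$ on $B$. Here $D$ is a ball in $M$, and $B$ is a small ball in the section through $p_0$, whose centre we call $\sigma_0$.

The submanifold $B$ is analytic, being the exponential image of a ball in $\nu_{p_0}M$. Let $v_i$ be an orthonormal basis of $T_{p_0}M$, and let $A_a$ be the shape operator for $a\in\nu_{p_0}M$. Then
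$$\theta(\exp a)=|J_1(1)\wedge\dots\wedge J_m(1)|,$$
where $J_i$ is the Jacobi field along $\exp(ta)$ with $J_i(0)=v_i$ and $J_i'(0)=-A_av_i$. Hence $\theta$ is analytic.

Let $\pi:D\times B\to B$ be the projection, and let $y^i$ be analytic coordinates on $B$. As in (1),
$$\Delta(y^i\circ\pi)=(\mathcal Ly^i)\circ\pi .$$
This is an analytic semilinear elliptic system for $\pi$ on an open subset of $N$, so $\pi$ is analytic [Mo]. Therefore $D=\pi^{-1}(\sigma_0)$ and the horizontal lifts $e_x:T_{\sigma_0}B\to\nu_xM$ are analytic.

Next we extend $B$ by the usual argument. A totally geodesic germ with tangent space $V$ extends to the exponential image of the ball in $V$ whose radius is the injectivity radius of $N$. This image is totally geodesic because its second fundamental form is analytic. Hence the germs obtained from $B$ by continuation form an analytic Riemannian manifold in which every geodesic can be prolonged by a fixed length. This manifold is complete. Let $\Sigma$ be its universal cover.

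By (E), the product chart extends to a map $\Phi_0:D\times\Sigma\to N$ satisfying (S1) and (S2). Write $\Phi_0^*\mathrm{vol}_N=\vartheta\,\mathrm{vol}_D\wedge\mathrm{vol}_\Sigma$. With a suitable orientation of $D$, the analytic function $\vartheta$ equals $\theta$ on $D\times B$. So it is independent of $x\in D$ everywhere, and it defines the required extension of $\theta$. ∎

Fix $p_0$ and this pair $(\Sigma,\theta)$. From now on, all sweeps have this type.

Call a smooth singular foliation $\mathcal F$ of an open set $U\subset N$ *admissible* if:

- **(A1)** Its regular leaves have codimension $k$, and its tangent distribution is analytic on the regular set. The singular set is closed and is a countable union of submanifolds of codimension at least two.
- **(A2)** Every vector normal to a leaf is tangent to a $k$-dimensional totally geodesic submanifold that is orthogonal to all leaves it meets and in which regular points are dense.

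We identify a foliation with its tangent distribution. The conditions are local, so admissible foliations form a sheaf.

An admissible foliation is a singular Riemannian foliation. Indeed, the set of times at which a geodesic is normal to the leaves is open by (A2). It is closed because the tangent spaces of the leaves are spanned by smooth vector fields.

**Lemma 4.** *Two admissible foliations of a connected open set $U$ that agree on a nonempty open subset are equal.*

*Proof.* By (A1), their common regular set $U'$ is open, dense and connected. So they agree on $U'$ by analyticity. For either foliation, the set of normal vectors is closed in $TU$. By (A2), each normal vector is a limit of normal vectors at regular points, and hence of normal vectors at points of $U'$. So the two foliations have the same normal vectors. ∎

We say that an admissible foliation $\mathcal F$ defined near $\Phi(x,\sigma)$ *fits* the sweep $\Phi$ at $(x,\sigma)$ if
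$$T_{\Phi(y,\tau)}\mathcal F=d\Phi_{(y,\tau)}(T_yD)\qquad\text{for all }(y,\tau)\text{ near }(x,\sigma).$$
The image under $\Phi$ of any neighbourhood of $(x,\sigma)$ has interior points, since $\{\theta\ne0\}$ is dense. By Lemma 4, at most one germ of an admissible foliation fits $\Phi$ at $(x,\sigma)$.

## 5. Extension to a ball of uniform size

**Proposition 5.** *For each $\sigma\in\Sigma$ there is $\varepsilon(\sigma)>0$ with the following property. Let $\Phi:D\times\Sigma\to N$ be any sweep, let $x_0\in D$, and put $q=\Phi(x_0,\sigma)$. Then $U=B(q,\varepsilon(\sigma))$ has an admissible foliation $\mathcal F$ such that:*

1. *$\mathcal F$ fits $\Phi$ at $(x_0,\sigma)$;*
2. *for each $p\in U$, the foliation $\mathcal F$ fits some sweep $\Phi'$ at a point $(x',\sigma')$ with $\Phi'(x',\sigma')=p$ and $d(\sigma,\sigma')\le d(q,p)$.*

The radius is independent of $\Phi$ and $x_0$, and $\theta(\sigma)=0$ is allowed. We may shrink $D$ around $x_0$ during the proof.

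*Proof.* Put $\mathfrak a=T_\sigma\Sigma$ and $\phi=\Phi(\cdot,\sigma)$. Let $e_x:\mathfrak a\to T_{\phi(x)}N$ be the differential of $\Phi(x,\cdot)$ at $\sigma$, so that
$$\Phi(x,\exp_\sigma a)=\exp(e_xa).$$
Let $\theta_\kappa$, of degree $\kappa\ge0$, be the lowest nonzero homogeneous term in the Taylor series of $\theta\circ\exp_\sigma$. Fix $a_0\ne0$ with $\theta_\kappa(a_0)\ne0$.

### Step 1. The map $\phi$ has constant rank $m-\kappa$

For $v\in T_xD$, put $J_v(\tau)=d\Phi_{(x,\tau)}(v)$. By (S1), this field along $\Phi(x,\cdot)$ is a Jacobi field along every geodesic of $\Sigma$. By (S1) and (S2), it and its covariant derivatives are normal to $\Phi(x,\cdot)$. At $\sigma$ we have
$$\nabla_aJ_v=\nabla_v(e\,a),\tag{2}$$
where $ea$ denotes the field $x\mapsto e_xa$ along $\phi$.

For commuting fields $v,w$ on $D$, differentiating (S2) gives $\langle\nabla_aJ_v,J_w\rangle=-\langle d\Phi(a),\nabla_v\,d\Phi(w)\rangle$. The right side is symmetric in $v$ and $w$. So for every tangent vector $a$ of $\Sigma$,
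$$\langle\nabla_aJ_v,J_w\rangle=\langle J_v,\nabla_aJ_w\rangle .\tag{3}$$

Let $\mathcal V_x=\ker d\phi_x$, and let $W_x$ be the orthogonal complement of $d\phi(T_xD)\oplus e_x\mathfrak a$ in $T_{\phi(x)}N$. These two spaces have the same dimension. By (3), for $a\in\mathfrak a$ we obtain a linear map
$$L_a:\mathcal V_x\to W_x,\qquad L_aw=\nabla_aJ_w ,$$
which depends linearly on $a$.

The map $L_{a_0}$ is invertible. Otherwise some $J_w$ with $w\ne0$ would vanish identically along $\exp_\sigma(ta_0)$. By (S3), so would $\theta$, contrary to the choice of $a_0$.

Evaluate (S3) on a basis of $T_xD$ that extends a basis of $\mathcal V_x$. This gives
$$\theta(\exp_\sigma ta)=C_x\,t^{\dim\mathcal V_x}\det L_a+O(t^{\dim\mathcal V_x+1}),$$
where $C_x\neq0$ is independent of $a$. Taking $a=a_0$ shows that $\dim\mathcal V_x=\kappa$. It also follows that
$$\det(L_aL_{a_0}^{-1})=\theta_\kappa(a)/\theta_\kappa(a_0).\tag{4}$$

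After shrinking $D$, the map $\phi$ is a submersion onto an embedded analytic submanifold $P_0$, and $\nu_{\phi(x)}P_0=e_x\mathfrak a\oplus W_x$.

### Step 2. Uniform extension of $P_0$

Let $f$ be the germ at $q$ of the squared distance from $P_0$. It is analytic and satisfies $|\nabla f|^2=4f$. Near $(x_0,\sigma)$ we have $f\circ\Phi=\psi$, where $\psi=d(\sigma,\cdot)^2$. By (1),
$$\Delta^i(\Delta^jf\cdot\Delta^lf)(q)=\lim_{\tau\to\sigma,\ \theta(\tau)\ne0}\mathcal L^i(\mathcal L^j\psi\cdot\mathcal L^l\psi)(\tau).$$
So the signature of $f$ depends only on $\sigma$. By Proposition 2, $f$ extends analytically to $B(q,r)$, where $r$ depends only on $\sigma$. Take $r$ smaller than the injectivity radius of $N$ and that of $\Sigma$ at $\sigma$. Set $\varepsilon(\sigma)=r/4$.

The identity $|\nabla f|^2=4f$ holds on all of $B(q,r)$. Hence $f\ge0$, the function $\sqrt f$ is locally $1$-Lipschitz, and $\sqrt{f(p)}\le d(q,p)$. On $\{f>0\}$ the gradient of $\sqrt f$ has unit length, so its integral curves are geodesics.

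Starting at $p\in B(q,r/2)$, follow $-\nabla\sqrt f$ for time $\sqrt{f(p)}$. The curve stays in $B(q,r)$ and ends at the point
$$R(p)=\exp_p(-\tfrac12\nabla f)\in f^{-1}(0),\qquad d(q,R(p))\le2\,d(q,p).$$
So $R$ is an analytic retraction of the open set $R^{-1}(B(q,r/2))$ onto $f^{-1}(0)\cap B(q,r/2)$. A retraction has locally constant rank near its image, so the components of this image are embedded analytic submanifolds. Let $P$ be the component containing $q$. It agrees with $P_0$ near $q$. Since $U=B(q,r/4)$ is connected, $R(U)\subset P$.

For $p\in U$, let $\xi(p)\in T_{R(p)}N$ be minus the final velocity of the geodesic $\exp_p(-\frac t2\nabla f)$, $0\le t\le1$. Then $\xi$ is analytic, and
$$\exp\xi(p)=p,\qquad|\xi(p)|=\sqrt{f(p)}\le d(q,p).\tag{5}$$
Along $\exp(t\xi(p))$ we have $\sqrt f=t|\xi(p)|$, while $\sqrt f\le d(\cdot,P)$ near $R(p)$. So this geodesic initially minimizes the distance to $P$, and $\xi(p)$ is normal to $P$. By (5) and equality of dimensions, $\xi:U\to\nu P$ is an open embedding, with $\xi(q)=0_q$.

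Shrink $D$ so that $P_0$ is a simply connected open subset of $P$ and the fibres of $\phi$ are connected.

### Step 3. A polar foliation of each normal space

Fix $y\in P_0$. On the fibre $\phi^{-1}(y)$, the map $x\mapsto e_xa\in\nu_yP$ has differential $L_a$, by (2). Therefore $x\mapsto e_xa_0$ is an immersion into a sphere in $\nu_yP$, with tangent spaces $W_x$ and normal spaces $e_x\mathfrak a$.

Each $ea$ is a parallel normal field of this immersion, with shape operator $-L_aL_{a_0}^{-1}$. By (4), the characteristic polynomial of this operator is
$$s\mapsto\theta_\kappa(sa_0+a)/\theta_\kappa(a_0),$$
which does not depend on $x$.

So (F2) extends the image to a compact isoparametric submanifold $S_y\subset\nu_yP$, which is a point if $\kappa=0$. The frames $e_x$ extend to a parallel normal frame on $S_y$. The values of this frame form a compact connected analytic $\kappa$-dimensional submanifold $\mathcal E_y$ of the manifold of linear isometric embeddings $\mathfrak a\to\nu_yP$. The map $e\mapsto ea_0$ identifies $\mathcal E_y$ with $S_y$.

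By construction, $x\mapsto e_x$ is a local diffeomorphism $\phi^{-1}(y)\to\mathcal E_y$. By (F2), the maps $\mathcal E_y\ni e\mapsto ea$, for $a\in\mathfrak a$, are submersions onto the leaves of a polar foliation $\mathcal G_y$ of $\nu_yP$. Its sections are the subspaces $e\mathfrak a$, $e\in\mathcal E_y$.

### Step 4. Normal parallel transport in $P_0$ preserves the sets $\mathcal E_y$

Let $w\in\mathcal V_x$, so that $J_w(\sigma)=0$. The symmetric part of $\nabla^2J_w$ vanishes at $\sigma$ by the Jacobi equation, and the skew part vanishes by the Ricci identity. Differentiating (3) at $\sigma$ in a direction $b$ therefore gives
$$\langle\nabla_aJ_v,L_bw\rangle=\langle\nabla_bJ_v,L_aw\rangle\qquad(v\in T_xD,\ a,b\in\mathfrak a).\tag{6}$$

Define
$$\mathcal H_x=\{v\in T_xD:\nabla_{a_0}J_v\perp W_x\}.$$
Since $L_{a_0}$ is invertible, $\mathcal H$ is a smooth distribution complementary to $\mathcal V$. For $v\in\mathcal H_x$, equation (6) with $b=a_0$ shows that $\nabla_aJ_v\perp W_x$ for every $a$. Also $\nabla_aJ_v\perp e_x\mathfrak a$. By (2), every field $ea$ is therefore parallel for the normal connection of $P$ along curves tangent to $\mathcal H$.

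Let $y(t)$ be a smooth curve in $P_0$, and fix $t_0$. Its $\mathcal H$-lifts starting in a fixed nonempty relatively compact open subset of $\phi^{-1}(y(t_0))$ exist for $t$ near $t_0$. So the parallel translate of $\mathcal E_{y(t_0)}$ to $y(t)$ shares a nonempty open subset with $\mathcal E_{y(t)}$. Both are compact connected analytic submanifolds of dimension $\kappa$, so they coincide. Compactness of the parameter interval gives the claim along the whole curve.

### Step 5. The foliation of $U$

Let $\tilde P$ be the universal cover of $P$, and let $\nu\tilde P$ be the pullback of $\nu P$. Lift $P_0$ to an open subset of $\tilde P$. Since $U$ is simply connected, $\xi$ lifts to an open embedding $U\to\nu\tilde P$ sending $q$ to $0_q$. We again call it $\xi$.

By (F3a), the holonomy group of $\nu\tilde P$ at $q$ is generated by loops in $P_0$. By Step 4, it preserves $\mathcal E_q$. So parallel transport defines $\mathcal E_y$ and $\mathcal G_y$ for all $y\in\tilde P$, consistently with Step 3. Put $\mathcal E=\bigcup_y\mathcal E_y$.

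Over an analytic coordinate ball $P'\subset\tilde P$, radial parallel transport gives an analytic trivialization $\nu\tilde P|_{P'}\cong P'\times\nu_qP$ in which $\mathcal E$ becomes $P'\times\mathcal E_q$. It follows that:

- $\mathcal E$ is a connected analytic manifold of dimension $m$;
- $x\mapsto e_x$ is a local diffeomorphism $D\to\mathcal E$;
- the maps $\mathcal E\ni e\mapsto ea$ are submersions onto the leaves of a singular foliation $\mathcal G$ of $\nu\tilde P$, whose leaves are locally products of $P'$ with leaves of $\mathcal G_q$.

Let $\mathcal F=\xi^*\mathcal G$. For $e\in\mathcal E$ and $|a|<\varepsilon(\sigma)$, define
$$\Phi'(e,\exp_\sigma a)=\exp(ea).$$
Then $\Phi'(e_x,\cdot)=\Phi(x,\cdot)$. By (E), $\Phi'$ extends to $\mathcal E\times\Sigma$ and satisfies (S1) and (S2).

To check (S3), write $\Phi'^*\mathrm{vol}_N=\omega_\tau\wedge\mathrm{vol}_\Sigma$, with $m$-forms $\omega_\tau$ on $\mathcal E$. The identity $\theta(\tau')\omega_\tau=\theta(\tau)\omega_{\tau'}$ holds on the image of $D$, hence everywhere. So $\omega_\tau=\theta(\tau)\mu'$ for a single form $\mu'$. Given $e\in\mathcal E$, the map $(e',a)\mapsto e'a$ is a local diffeomorphism at $(e,ta_0)$ for $t>0$. The normal exponential map is a local diffeomorphism at $t\,ea_0$ for small $t$. So $\mu'$ does not vanish at $e$. Thus $\Phi'$ is a sweep.

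Whenever $ea\in\xi(U)$, we have $\Phi'(e,\exp_\sigma a)=\xi^{-1}(ea)$. At such points,
$$T\mathcal F=d\Phi'(T_e\mathcal E).\tag{7}$$

We now check that $\mathcal F$ is admissible. Condition (A1) follows from the local product description, (F4) and (7).

For (A2), let $p\in U$ and $z=\xi(p)\in\nu_y\tilde P$. Let $H\subset\nu_y\tilde P$ be the Euclidean normal space at $z$ to the leaf of $\mathcal G_y$. Its dimension is the codimension of the leaf of $\mathcal F$ through $p$. Since $\mathcal G_y$ is polar, $H$ is the union of the subspaces $e\mathfrak a$, $e\in\mathcal E_y$, that contain $z$.

For each such $e$, the submanifold $\xi^{-1}(e\mathfrak a)$ is an open piece of $\Phi'(e,\cdot)$. It is totally geodesic by (S1), and orthogonal to the leaves by (S2) and (7). Its points with $\theta\ne0$ are regular and dense in it. So $d(\xi^{-1})_z(H)$ is orthogonal to the leaf through $p$, and by dimension it is the whole normal space. This proves (A2).

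Finally, write $\xi(p)=ea$ and put $\sigma'=\exp_\sigma a$. By (7), $\mathcal F$ fits $\Phi'$ at $(e,\sigma')$. By (5), $d(\sigma,\sigma')\le|a|\le d(q,p)$. This proves assertion 2. Also $\mathcal F$ fits $\Phi'$ at $(e_{x_0},\sigma)$, which gives assertion 1. ∎

## 6. Proof of Theorem A

Let $\mathcal S\to N$ be the space of germs of admissible foliations, with its sheaf topology. The projection is a local homeomorphism, and $\mathcal S$ is Hausdorff by Lemma 4.

For a sweep $\Phi$, let $\hat\Phi(x,\sigma)$ be the unique germ that fits $\Phi$ at $(x,\sigma)$. It exists by Proposition 5. Fitting is an open condition on $(x,\sigma)$, so $\hat\Phi:D\times\Sigma\to\mathcal S$ is a continuous lift of $\Phi$.

Let $\hat N$ be the component of $\mathcal S$ containing $\hat p_0=\hat\Phi_0(p_0,\sigma_0)$, with the Riemannian metric pulled back from $N$. For $\hat q\in\hat N$, write $\hat q\sim\sigma$ if $\hat q=\hat\Phi(x,\sigma)$ for some sweep $\Phi$ and some $x$. Whenever $\hat q\sim\sigma$, the following hold.

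- **(H)** For every $\sigma'\in\Sigma$ there is $\hat p\sim\sigma'$ with $d(\hat q,\hat p)\le d(\sigma,\sigma')$.
- **(V)** Closed balls about $\hat q$ of radius less than $\varepsilon(\sigma)$ are compact. For every $\hat p\in B(\hat q,\varepsilon(\sigma))$ there is $\sigma'$ with $\hat p\sim\sigma'$ and $d(\sigma,\sigma')\le d(\hat q,\hat p)$.

For (H), take $\hat p=\hat\Phi(x,\sigma')$ and use (S1). For (V), the foliation of Proposition 5 defines a continuous section of $\hat N\to N$ over $B(q,\varepsilon(\sigma))$ through $\hat q$. Lifts of paths are unique because $\hat N$ is Hausdorff. So every path from $\hat q$ of length less than $\varepsilon(\sigma)$ stays in the image of this section. Both claims now follow from Proposition 5.

**Claim.** *Let $\gamma:[0,T)\to\hat N$, with $T<\infty$, be a unit speed geodesic starting at $\hat p_0$. Then $\gamma(t)$ converges as $t\to T$ to a point $\hat p$, and $\hat p\sim\sigma'$ for some $\sigma'$.*

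To prove this, put
$$\delta(t)=\inf\{d(\sigma_0,\sigma):\gamma(t)\sim\sigma\},\qquad t_*=\sup\{t<T:\delta(t)\le t\},$$
where $\inf\emptyset=\infty$. Note that $\delta(0)=0$.

Choose $t_i\to t_*$ and $\sigma_i$ with $\gamma(t_i)\sim\sigma_i$ and $d(\sigma_0,\sigma_i)\le t_*+1/i$. Since $\Sigma$ is complete, we may assume that $\sigma_i\to\sigma$, where $d(\sigma_0,\sigma)\le t_*$. By (H), there are points $\hat q_i\sim\sigma$ with $d(\hat q_i,\gamma(t_i))\to0$. Now (V) applies at every $\hat q_i$ with the same radius $\varepsilon(\sigma)$.

Suppose $t_*<T$, and choose $t\in(t_*,T)$ with $t-t_*<\varepsilon(\sigma)$. Then (V) gives
$$\delta(t)\le d(\sigma_0,\sigma)+\limsup_i d(\hat q_i,\gamma(t))\le t ,$$
contrary to the definition of $t_*$. So $t_*=T$.

For large $i$, the tail $\gamma([t_i,T))$ lies in the compact closed ball of radius $\varepsilon(\sigma)/2$ about $\hat q_i$. It has finite length, so it converges. Applying (V) to the limit proves the Claim.

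**Existence.** By the Claim, all geodesics from $\hat p_0$ are defined for all time. By the Hopf–Rinow theorem, $\hat N$ is complete and each of its points lies on such a geodesic. So each $\hat p\in\hat N$ satisfies $\hat p\sim\sigma$ for some $\sigma$.

Since $\hat N$ is complete, the local isometry $\hat N\to N$ is a covering. It is a diffeomorphism because $N$ is simply connected. Its inverse defines an admissible foliation $\mathcal F$ of all of $N$. By (A2) and (F4), $\mathcal F$ is polar and has closed leaves.

At each regular point, $\mathcal F$ fits a sweep at some $(x,\sigma)$, and necessarily $\theta(\sigma)\ne0$. In the resulting chart the metric is $g_\tau\oplus h$. By (S3), the trace of the second fundamental form of the leaves is $-\nabla\log|\theta|$. This field is lifted from $\Sigma$. Such fields are parallel in the normal bundles of the leaves, by (2) and because $\nabla_aJ_v$ is orthogonal to the sections. So $\mathcal F$ is isoparametric.

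For each $p\in M$, the parallel submanifolds of a small neighbourhood of $p$ in $M$ define a germ of a regular foliation. This germ is admissible by Lemma 3 applied at $p$; admissibility does not refer to $(\Sigma,\theta)$. We obtain a continuous map $M\to\mathcal S$ that sends $p_0$ to $\hat p_0$. Since $M$ is connected, its image lies in $\hat N$. So every $p\in M$ is a regular point of $\mathcal F$, and $T_pM=T_p\mathcal F$. Hence $M$ is an open part of a regular leaf.

**Uniqueness.** Let $\mathcal F'$ be another isoparametric foliation with this property. Near a regular point, its leaves are the parallel submanifolds of an isoparametric submanifold. So its regular distribution is analytic by Lemma 3, and $\mathcal F'$ is admissible by (F4). It agrees with $\mathcal F$ near $p_0$. By Lemma 4, $\mathcal F'=\mathcal F$. ∎

Simple connectivity cannot be omitted. A small circle in a flat $2$-torus is isoparametric. A global extension would lift to the foliation of $\mathbb R^2$ by concentric circles, which is not invariant under the lattice.

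## 7. Proofs of the corollaries

*Corollary B.* By Theorem A, $M$ is an open part of a regular leaf of a polar foliation $\mathcal F$ of $\mathbb HP^n$. These foliations are classified in [DG, DK]. Conversely, their regular leaves are isoparametric [LR].

The Hopf pullback of $\mathcal F$ is a polar foliation of $S^{4n+3}$ ([DG, Proposition 2.1], [Ly, Proposition 9.1]). So the preimage of $M$ is isoparametric. The sections of the pullback are great spheres orthogonal to the Hopf fibres. They therefore project to totally real submanifolds, and these are the sections of $M$. ∎

*Corollary C.* Extend $M$ by Theorem A. By [DMR, Main Theorem], $\mathbb OP^2$ has exactly eight nontrivial polar foliations up to congruence. They are the concentric geodesic spheres, the tubes around $\mathbb HP^2$, and six foliations of codimension two. This gives part 1.

By [Ly, Theorem 1.1] and [Wi, Theorem A], every polar foliation of a space as in part 2, other than the foliation by points, has flat sections. This gives part 2. ∎

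The preprints [DMR] and [Wi] are used only in Corollary C.
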